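\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{v_{\otimes}}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
\newtheorem*{theoUn}{Theorem}
\newtheorem*{corUn}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{key}[thm]{Key Lemma}
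\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}

\title[Stability thresholds in positive characteristic]{Stability thresholds in
positive characteristic: quasi-monomial minimisers via differential forms on
valuation rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be a big line bundle on a smooth projective variety over an algebraically
closed field of characteristic $p>0$. We show that the stability threshold
$\delta(L)$ is computed by a valuation, and that every valuation computing it is
quasi-monomial. For smooth varieties, this proves the positive characteristic
version of the conjecture of Blum and Jonsson on $\delta(L)$. There is no
restriction on $p$ or on the dimension, and neither resolution of singularities
nor the minimal model programme is used.
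\end{abstract}

\maketitle

\section{Introduction}

This paper is about the valuations which compute the stability threshold, or
$\delta$-invariant, of Fujita--Odaka \cite{FO18} and Blum--Jonsson \cite{BJ20}.

\subsection*{Programme}

Let $X$ be a smooth projective variety of dimension $n$ and $L$ a big line bundle.
A prime divisor $E$ over $X$ has a log discrepancy $A(\ord_E)$, and the sections of
the powers of $L$ have an asymptotic average order of vanishing $S(\ord_E)$. The
stability threshold is
\[ \delta(L)=\inf_E \frac{A(\ord_E)}{S(\ord_E)}. \]
For a complex Fano variety, $\delta(-K_X)\geq 1$ is equivalent to K-semistability,
and $\delta(-K_X)>1$ to uniform K-stability, \cite[Thm.~B]{BJ20}.

To find a minimiser one passes from divisors to all real valuations of the function
field. A general valuation has little geometric meaning: neither its value group nor
its residue field need be finitely generated. Blum and Jonsson, working over
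$\mathbb{C}$, conjectured that a minimiser is nevertheless \emph{quasi-monomial},
that is, monomial in suitable coordinates on a birational model. This is a global
analogue of a conjecture of Jonsson and Musta\c{t}\u{a} \cite{JM12}. It is now a
theorem in characteristic $0$, where it is the first step towards optimal
degenerations of Fano varieties, \cite{LXZ22}. We treat characteristic $p$.

\subsection*{Results}

Write $S_m$ and $\delta_m$ for the versions of $S$ and $\delta$ which use only the
sections of $L^m$. The log discrepancy of an arbitrary valuation is described below.

\begin{theoUn}
Let $k$ be an algebraically closed field of characteristic $p>0$, let $X$ be a smooth
projective variety over $k$, and let $L$ be a big line bundle on $X$.
\begin{enumerate}
\item (Prop.~\ref{prop:uniform}, Cor.~\ref{cor:limit}) The functions $S_m/A$
converge to $S/A$ uniformly on the set of valuations with $A(v)<\infty$, and
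$\delta_m(L)$ converges to $\delta(L)$.
\item (Thm.~\ref{thm:main}) Every valuation with $A(v)<\infty$ satisfies
\[ A(v)\geq \delta(L)\,S(v). \]
\item (Thm.~\ref{thm:main}) If equality holds, then $v$ is quasi-monomial.
\item (Thm.~\ref{thm:exists}) There is a valuation for which equality holds.
\end{enumerate}
\end{theoUn}

The field $k$ may be countable, for instance $\overline{\mathbb{F}}_p$. Our
birational models are smooth but need not be proper, so that quasi-monomial is the
same as Abhyankar, see Proposition~\ref{prop:KK}. Taking $L=-K_X$ in (2)--(4) gives:

\begin{corUn}
A smooth Fano variety $X$ over $k$ has $\delta(-K_X)>1$ if and only if $A(v)>S(v)$
for every quasi-monomial valuation $v$.
\end{corUn}

The conjecture in \cite{BJ20} also allows klt singularities, and has a counterpart
for the $\alpha$-invariant. We do not prove these variants, see
Section~\ref{sec:future}.

\subsection*{Earlier work}

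Over $\mathbb{C}$, minimisers for ample $L$ were constructed in
\cite[Thm.~E]{BJ20}. That they are quasi-monomial follows from the work of Xu
\cite{Xu20}; see \cite{BLX22} for log Fano pairs with $\delta\leq 1$. Peng \cite{Pen}
obtained quasi-monomial minimisers for big line bundles, and Kim and Lee \cite{KL}
did so over every algebraically closed field of characteristic $0$. These results
depend on the minimal model programme and on boundedness of complements. Recently
Bao, Guan, Mi, Sun, Yuan and Zhou \cite{BGM} proved the strong
Jonsson--Musta\c{t}\u{a} conjecture in characteristic $0$. Like ours, their proof
ends with a counting argument, but it rests on $L^2$ methods. For the characteristic
$0$ analogue of (1), which uses multiplier ideals, see \cite{BJ20,BL22}.

In characteristic $p$, Canton \cite{Can} defined log discrepancies of arbitrary
valuations and showed that log canonical thresholds of graded sequences of ideals
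are computed by valuations. He left the Abhyankar property of these valuations as a
conjecture. We know of no earlier proof of (3) or (4) in positive characteristic.

\subsection*{Main tool}

Instead of log resolutions we use the differential forms
\[ \dlog t=\frac{dt_1}{t_1}\wedge\dots\wedge\frac{dt_n}{t_n},
\qquad t_1,\dots,t_n\in k(X)^*. \]
The log discrepancy $A(v)$ is the supremum of their pole orders along $v$. This is
Temkin's K\"ahler seminorm \cite{Tem16} in additive notation. The technique of
replacing a desingularisation by differential forms on non-noetherian valuation
rings is also found in the work of Huber and Kelly \cite{HK18}.

The supremum need not be attained. However, if $t$ nearly attains it, then $t$ is a
nearly orthogonal $p$-basis. Taylor expansion in $t$ at the generic point of $X$ then
converges on a polydisc of radius $e^{-\eps}$ with $\eps$ small, an analogue of
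Dwork's generic disc. Its Gauss valuation perturbs $v$ and raises the log
discrepancy by at most $n\eps$. It is defined over a bigger field, but an argument
with jet schemes shows that it still obeys the inequality given by $\delta(L)$.

If $v$ is not quasi-monomial, then its graded ring has transcendence degree $r<n$.
The sections of $L^m$ form a space of dimension about $m^n$, so one of them vanishes
to order about $m^{n/r}$ at the generic point of the graded ring. As a consequence
the perturbation raises $S$ by an arbitrarily large multiple of $\eps$, and $v$
cannot be a minimiser.

\subsection*{Outline of the paper}

Section~\ref{sec:basics} fixes notation and introduces log discrepancies.
Section~\ref{sec:frob} contains the estimates coming from Frobenius, and part (1) of
the theorem. In Section~\ref{sec:discs} we bound orders of vanishing on polydiscs
and attach polydiscs to a valuation. Parts (2) and (3) are proved in
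Section~\ref{sec:qm}, and part (4) in Section~\ref{sec:exists}.
Section~\ref{sec:future} lists some remaining questions.

\section{Valuations and general definitions}\label{sec:basics}

\subsection{Notation}

We fix an algebraically closed field $k$ of characteristic $p>0$. The letter $q$
always stands for a power $p^e$. Let $X$ be a smooth connected projective
$k$-variety of dimension $n\geq 1$, with function field $K$ and canonical bundle
$\omega_X$. Let $L$ be a big line bundle, and put
\[ R_m=H^0(X,L^m),\qquad N_m=\dim_k R_m,\qquad \nu=\lim_{m\to\infty}N_m/m^n. \]
The limit exists and is positive, \cite{LM09}. We only consider $m\geq1$ with
$N_m>0$. As $L$ is big, every element of $K$ is a quotient of two elements of some
$R_m$.

A \emph{valuation on $X$} is a non-trivial valuation $v\colon K^*\to\RR$ which is
trivial on $k$. We write $\OO_v$, $\kappa(v)$ and $\Gamma_v$ for its ring, residue
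field and value group, and put $v(0)=\infty$. The value of a rational section of a
line bundle is computed in a trivialisation at the centre of $v$. This applies in
particular to rational $n$-forms.

A \emph{standard open} is a non-empty affine open $U\subseteq X$ together with
\'etale coordinates $x_1,\dots,x_n$ and a trivialisation of $L$. We write
$dx=dx_1\wedge\dots\wedge dx_n$ and regard $R_m$ as a subspace of $\OO(U)$.

\subsection{Graded rings}

Let $\FF^\lambda=\FF_v^\lambda$ be the filtration given by the condition
$v\geq\lambda$. The graded ring $\gr K$ is a domain with degree zero part
$\kappa(v)$, and its non-zero homogeneous elements are invertible. The initial form
of $g\in K^*$ is denoted $\bar g$.

A basis of a finite dimensional $k$-subspace $V\subseteq K$ is \emph{adapted} if its
initial forms are linearly independent over $k$. Since $\dim\gr V=\dim V$, adapted
bases exist, and they extend to adapted bases of bigger finite dimensional
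subspaces. We put
\[ \Sigma_m(v)=\int_0^\infty\dim\FF^\lambda R_m\,d\lambda,
\qquad S_m(v)=\frac{\Sigma_m(v)}{mN_m}. \]
Every linearly independent family $(s_i)$ in $R_m$ satisfies
$\sum v(s_i)\leq\Sigma_m(v)$, with equality for an adapted basis.

\begin{defn}
The \emph{Abhyankar rank} of $v$ is
\[ r(v)=\dim_\Q(\Gamma_v\otimes\Q)+\trdeg(\kappa(v)/k). \]
\end{defn}

We have $1\leq r(v)\leq n$ by Abhyankar's inequality.

\begin{lemma}\label{lem:trdeg}
The transcendence degree of $\gr K$ over $k$ is at most $r(v)$.
\end{lemma}

\begin{proof}
Choose non-zero homogeneous elements whose degrees form a basis of
$\Gamma_v\otimes\Q$. Every homogeneous element has a power which is a Laurent
monomial in these times an element of $\kappa(v)$.
\end{proof}

\subsection{Quasi-monomial valuations}

A \emph{chart} consists of a birational morphism $Y\to X$ from a smooth affine
variety, \'etale coordinates $y_1,\dots,y_n$ on $Y$, and an integer $1\leq d\leq n$
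such that $Z=V(y_1,\dots,y_d)$ is non-empty and irreducible. Given
$\alpha\in\RR_{>0}^d$, let $\fa_\lambda\subseteq\OO(Y)$ be the ideal generated by the
monomials $y_1^{i_1}\cdots y_d^{i_d}$ with
$\alpha_1i_1+\dots+\alpha_di_d\geq\lambda$. The associated graded ring is a
polynomial ring in $d$ variables over $\OO(Z)$, hence a domain. Therefore
$v(g)=\max\{\lambda : g\in\fa_\lambda\}$ defines a valuation.

\begin{defn}
The valuations obtained in this way are called \emph{quasi-monomial}.
\end{defn}

For $d=1$ these are the \emph{divisorial} valuations, that is, the positive multiples
of $\ord_E$ for a prime divisor $E$ on a normal birational model of $X$.

\begin{prop}[Knaf--Kuhlmann]\label{prop:KK}
A valuation $v$ is quasi-monomial if and only if $r(v)=n$.
\end{prop}

\begin{proof}
Necessity follows from Lemma~\ref{lem:trdeg}. Suppose $r(v)=n$, and put
$d=\dim_\Q(\Gamma_v\otimes\Q)$. Since $k$ is perfect, \cite[Thm.~1.1]{KK05} says the
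following. For any finite set $F\subseteq\OO_v\setminus\{0\}$ there is a model $Y$ of
$K$ on which $v$ is centred at a smooth point of codimension $d$, with regular
parameters $y_1,\dots,y_d$ such that each element of $F$ is a unit times a monomial
in them.

Let $F$ contain generators of the coordinate ring of an affine neighbourhood of the
centre of $v$ on $X$, and elements whose values span $\Gamma_v\otimes\Q$. After
shrinking $Y$ and adding further coordinates we obtain a chart, and the numbers
$\alpha_i=v(y_i)$, $i\leq d$, are linearly independent over $\Q$. Distinct monomials
then have distinct values, so $v$ is the valuation attached to $\alpha$.
\end{proof}

\subsection{Log discrepancies}

A \emph{frame} is a tuple $t\in(K^*)^n$ with $\dlog t\neq0$. Equivalently, $t$ is a
separating transcendence basis of $K/k$. For every $q$, the monomials $t^I$ with
$I\in\{0,\dots,q-1\}^n$ then form a basis of $K$ over $K^q$.

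\begin{defn}[cf.\ \cite{Tem16}]
For a valuation $v$ and a frame $t$ we put $a(v,t)=-v(\dlog t)$. The \emph{log
discrepancy} of $v$ is
\[ A(v)=\sup_t a(v,t)\in(0,\infty]. \]
\end{defn}

To see that $A(v)>0$, take for $t$ \'etale coordinates near the centre of $v$, one
of which vanishes at the centre.

\begin{lemma}\label{lem:monomial}
Let $v$ be given by a chart $(Y,y,d)$ and weights $\alpha$. Let $x$ be \'etale
coordinates near its centre on $X$, and write $dx=h\,dy$. Then
\[ A(v)=\alpha_1+\dots+\alpha_d+v(h). \]
In particular $A(\ord_E)=1+\ord_E(K_{Y/X})$ is the usual log discrepancy.
\end{lemma}

\begin{proof}
The right hand side is $a(v,y)$. The derivations $y_i\,\partial/\partial y_i$
preserve the ideals $\fa_\lambda$. Hence $(y_i/g)\,\partial g/\partial y_i\in\OO_v$
for all non-zero $g\in\OO(Y)$, and so for all $g\in K^*$. Taking determinants gives
$\dlog t\in\OO_v\dlog y$ for every frame $t$.
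\end{proof}

\begin{rem}
Parts (2)--(4) of the theorem in the introduction imply the same statements for any
function $A'\geq A$ which agrees with $A$ on quasi-monomial valuations. When log
resolutions exist, the log discrepancy of \cite{JM12} is such a function. Indeed,
its value at $v$ is the limit of $A$ along quasi-monomial valuations converging to
$v$, and $A$ is lower semicontinuous.
\end{rem}

\section{Frobenius estimates}\label{sec:frob}

In this section $v$ is a valuation with $A(v)<\infty$.

\subsection{Almost orthogonality}

Fix a frame $t$ and put
\[ \theta=A(v)-a(v,t)\geq0. \]
By the choice of $t$ we can make $\theta$ as small as we like.

\begin{lemma}\label{lem:orth}
Write $g\in K$ as $g=\sum_I g_I^q\,t^I$ with $I\in\{0,\dots,q-1\}^n$. Then for all $I$
\[ v(g_I^q\,t^I)\geq v(g)-n(q-1)\theta. \]
\end{lemma}

\begin{proof}
Let $\partial_i=t_i\,\partial/\partial t_i$. If $\partial_ig\neq0$, then replacing
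$t_i$ by $g$ gives a frame $t'$ with $\dlog t'=(\partial_ig/g)\dlog t$. The
inequality $a(v,t')\leq A(v)$ reads
\[ v(\partial_ig)\geq v(g)-\theta. \]
The projection of $K$ onto the summand $K^pt^I$ is the operator
$\prod_i\bigl(1-(\partial_i-I_i)^{p-1}\bigr)$. It is a polynomial of degree $n(p-1)$
in the $\partial_i$ with coefficients in $\mathbb{F}_p$. This proves the case $q=p$.

Assume the claim for $q$. Write $g=\sum_Jg_J^p\,t^J$ and
$g_J=\sum_Ig_{J,I}^q\,t^I$. Then
\[ v\bigl((g_{J,I}^q\,t^I)^pt^J\bigr)\geq v(g_J^p\,t^J)-np(q-1)\theta
\geq v(g)-n(pq-1)\theta, \]
which is the claim for $pq$.
\end{proof}

As $K/k(t)$ is finite separable, there is a unique $k$-algebra homomorphism
\[ K\to K[[\tau_1,\dots,\tau_n]],\qquad g\mapsto\sum_JD_J(g)\,\tau^J, \]
with $D_0(g)=g$ and $t_i\mapsto t_i(1+\tau_i)$.

\begin{cor}\label{cor:taylor}
We have $v(D_J(g))\geq v(g)-np\,\theta\,|J|$ for all $g\in K$ and all $J$.
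\end{cor}

\begin{proof}
Suppose $J\neq0$ and let $q$ be the least power of $p$ which exceeds all $J_i$. Then
$q\leq p|J|$. The image of a $q$-th power is constant modulo
$(\tau_1^q,\dots,\tau_n^q)$, so $D_J(g)=\sum_I\binom{I}{J}g_I^q\,t^I$. Now apply
Lemma~\ref{lem:orth}.
\end{proof}

\subsection{The Cartier operator}

Let $C^e$ be the $e$-th iterate of the Cartier operator on rational $n$-forms. For
any frame $t$ it is given, in the notation of Lemma~\ref{lem:orth}, by
\[ C^e(g\dlog t)=g_0\dlog t. \]
For a line bundle $P$ it induces a $p^{-e}$-linear map
$\omega_X\otimes P^q\to\omega_X\otimes P$. The next inequality is familiar from the
theory of $F$-singularities, cf.~\cite{Can}.

\begin{lemma}\label{lem:cartier}
Every rational section $\eta$ of $\omega_X\otimes P^q$ satisfies
\[ v(C^e\eta)\geq v(\eta)/q-A(v). \]
\end{lemma}

\begin{proof}
Trivialise $P$ at the centre of $v$ and write $\eta=g\dlog t$. With $a=a(v,t)$ we
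have $v(g)=v(\eta)+a$. Lemma~\ref{lem:orth} gives $v(g_0)\geq v(g)/q-n\theta$. Hence
\[ v(C^e\eta)=v(g_0)-a\geq v(\eta)/q-(1-1/q)\,a-n\theta. \]
Let $\theta$ tend to $0$.
\end{proof}

\begin{cor}\label{cor:izumi}
There is a constant $c_1$, independent of $v$ and $m$, such that
$v(s)\leq c_1mA(v)$ for all non-zero $s\in R_m$.
\end{cor}

\begin{proof}
Let $\deg L$ be the degree with respect to a fixed projective embedding of $X$. The
multiplicity of $s$ at any point is at most $m\deg L$. Choose $q$ with
$m\deg L<q\leq pm\deg L$.

Take a closed point in the closure of the centre of $v$, with regular parameters
$x_1,\dots,x_n$. Write a local equation of $s$ as $f=\sum f_I^q\,x^I$, with $f_I$ in
the local ring. Some $f_I$ is a unit, since the multiplicity is less than $q$. With
$I'_i=q-1-I_i$ we have $C^e(fx^{I'}dx)=f_I\,dx$. Lemma~\ref{lem:cartier} gives
$0\geq v(f)/q-A(v)$, so we can take $c_1=p\deg L$.
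\end{proof}

\subsection{The stability threshold}

By Corollary~\ref{cor:izumi}, the multiplicative filtration $\FF_v$ of the section
ring of $L$ is linearly bounded. For such a filtration, over any field, the
distributions of the jumps on $R_m$, rescaled by $1/m$, converge weakly,
\cite[Thm.~1.11]{BC11}. Their supports are uniformly bounded, so the limit
\[ S(v)=\lim_{m\to\infty}S_m(v)\leq c_1A(v) \]
exists. Equivalently, $\Sigma_m(v)/m^{n+1}$ converges to $\nu S(v)$.

\begin{prop}\label{prop:uniform}
We have $S(v)>0$. There is a sequence $\rho_m\to0$, independent of $v$, such that
$|S_m(v)-S(v)|\leq\rho_mA(v)$.
\end{prop}

\begin{proof}
As $L$ is big, we can choose $m_0$, sections $b_0,\dots,b_n\in R_{m_0}$ such that the
$t_i=b_i/b_0$ form a frame, and non-zero sections $\eta$ of $\omega_X\otimes L^{m_0}$
and $\zeta$ of $\omega_X^{-1}\otimes L^{m_0}$. Put $c=(n+2)m_0$. For
$I\in\{0,\dots,q-1\}^n$ let $b_I=b_0^{nq}t^I\in R_{qnm_0}$.

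Let $(s_i)$ be an adapted basis of $R_m$. The elements $s_i^qb_I$ of $R_{q(m+nm_0)}$
are linearly independent, because the $t^I$ are so over $K^q$ and $k$ is perfect.
Hence $\Sigma_{q(m+nm_0)}(v)\geq q^{n+1}\Sigma_m(v)$. Letting $q\to\infty$ we find
\begin{equation}\label{eq:lower}
\Sigma_m(v)\leq\nu S(v)\,(m+c)^{n+1}.
\end{equation}
Since $v$ is non-trivial, $\Sigma_m(v)>0$ for some $m$. Thus $S(v)>0$.

For the opposite estimate, consider the $p^{-e}$-linear map
\[ R_{qm}\to(R_{m+c})^{\oplus q^n},\qquad
s\mapsto\bigl(\zeta\cdot C^e(s\,b_I\,b_0^{q-1}\eta)\bigr)_I. \]
It is injective, because the $t^I$ span $K$ over $K^q$ and $C^e\neq0$. By
Lemma~\ref{lem:cartier} it sends $\FF^\lambda$ into $\FF^{\lambda/q-A(v)}$. Comparing
dimensions and integrating over $\lambda$ gives
$\Sigma_{qm}(v)\leq q^{n+1}\bigl(\Sigma_{m+c}(v)+A(v)N_{m+c}\bigr)$. Letting
$q\to\infty$ we find
\begin{equation}\label{eq:upper}
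\nu S(v)\,m^{n+1}\leq\Sigma_{m+c}(v)+A(v)N_{m+c}.
\end{equation}
For large $m$, the inequalities \eqref{eq:lower} and \eqref{eq:upper} combine to
\[ \frac{\nu(m-c)^{n+1}}{mN_m}\,S(v)-\frac{A(v)}{m}\;\leq\;S_m(v)\;\leq\;
\frac{\nu(m+c)^{n+1}}{mN_m}\,S(v). \]
Both coefficients of $S(v)$ tend to $1$, and $S(v),S_m(v)\leq c_1A(v)$.
\end{proof}

\begin{defn}
With $E$ running through the prime divisors over $X$, we put
\[ \delta=\delta(L)=\inf_E\frac{A(\ord_E)}{S(\ord_E)},\qquad
\delta_m=\delta_m(L)=\inf_E\frac{A(\ord_E)}{S_m(\ord_E)}. \]
\end{defn}

\begin{cor}\label{cor:limit}
We have $0<\delta<\infty$ and $\lim_m\delta_m=\delta$.
\end{cor}

\begin{proof}
We have just seen that $0<1/\delta\leq c_1$ and $|1/\delta_m-1/\delta|\leq\rho_m$.
\end{proof}

\section{Polydiscs}\label{sec:discs}

\subsection{Jets}

Let $U$ be a standard open and $0\neq f_0\in\OO(U)$. The log canonical threshold
$\lct(f_0)$ is the infimum of $A(\ord_E)/\ord_E(f_0)$ over all $E$ with centre in
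$U$. By the definition of $\delta_m$,
\begin{equation}\label{eq:basis}
\lct(s_1\cdots s_{N_m})\geq\frac{\delta_m}{mN_m}
\qquad\text{for every basis $(s_i)$ of $R_m$.}
\end{equation}
Write $J_\ell(-)$ for the scheme of $k[z]/z^\ell$-valued points. Thus $J_\ell(U)$ is
smooth and irreducible of dimension $n\ell$.

\begin{thm}[Zhu {\cite{Zhu17}}]\label{thm:zhu}
We have
\[ \lct(f_0)=\inf_{\ell\geq1}
\frac{\codim\bigl(J_\ell(V(f_0)),J_\ell(U)\bigr)}{\ell}. \]
\end{thm}

In characteristic $0$ this is due to Musta\c{t}\u{a} \cite{Mus02}. Zhu's proof does
not use resolution. The rescaling of jets in the next proof is the device used for
semicontinuity in these two papers.

\begin{lemma}\label{lem:jets}
Let $f\in\OO(U)\otimes_kk[[z]]$ have non-zero reduction $f_0$ modulo $z$. Let
\[ \psi\colon\OO(U)\to(k[z]/z^\ell)[\tau_1,\dots,\tau_n] \]
be a $k$-algebra homomorphism whose $k[[z]]$-linear extension kills $f$. Suppose that
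the matrix $(\partial\psi(x_i)/\partial\tau_j)|_{\tau=0}$ lifts to a matrix over
$k[[z]]$ whose determinant has order $b$. Then $\lct(f_0)\leq b/\ell$.
\end{lemma}

\begin{proof}
Substituting jets for the $\tau_j$ defines a morphism $J_\ell(\Af^n)\to J_\ell(U)$.
Let $W$ be the closure of its image. It is irreducible, and every jet $\xi\in W$
satisfies $f(z,\xi(z))=0$ modulo $z^\ell$.

Compose this morphism with $x\colon J_\ell(U)\to J_\ell(\Af^n)$. The differential of
the composite at the origin is the given matrix, acting on $(k[z]/z^\ell)^n$. Its
cokernel has dimension at most $b$ over $k$. The generic rank of the differential is
therefore at least $n\ell-b$, and so $\dim W\geq n\ell-b$.

Let $W'$ be the closure of the image of
\[ \Af^1\times W\to\Af^1\times J_\ell(U),\qquad
(\mu,\xi(z))\mapsto(\mu,\xi(\mu z)). \]
It is irreducible of dimension $\dim W+1$, and its points $(\mu,\xi)$ satisfy
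$f(\mu z,\xi(z))=0$ modulo $z^\ell$. The fibre of $W'$ over $\mu=0$ is non-empty,
hence of dimension at least $\dim W$. It is contained in $J_\ell(V(f_0))$. Now apply
Theorem~\ref{thm:zhu}.
\end{proof}

\subsection{The index inequality}

Let $\Omega\supseteq k$ be an algebraically closed field with a non-trivial real
valuation $v$ which is trivial on $k$, and let $\OO$ be its valuation ring. The value
group is divisible, hence dense in $\RR$. Let
$T\subseteq\OO[[\tau_1,\dots,\tau_n]]$ be the ring of series for which the values of
the coefficients tend to $\infty$. The minimum of these values defines the Gauss
valuation on $T\otimes_\OO\Omega$.

\begin{defn}
A \emph{polydisc} in a standard open $U$ is a $k$-algebra homomorphism
$\phi\colon\OO(U)\to T$ such that
\[ \beta=\det(\partial\phi(x_i)/\partial\tau_j)|_{\tau=0} \]
is non-zero. We put $b(\phi)=v(\beta)$. For $f\in\OO(U)\otimes_k\Omega$ we write
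$w_\phi(f)\in\RR\cup\{\infty\}$ for the Gauss valuation of its image under the
$\Omega$-linear extension of $\phi$.
\end{defn}

A \emph{lattice} in $R_m\otimes_k\Omega$ is an $\OO$-submodule $\Lambda$ spanned by
an $\Omega$-basis. Its \emph{index} is $\ind(\Lambda)=-v(\det G)$, where the matrix
$G$ expresses such a basis in terms of a $k$-basis of $R_m$.

\begin{prop}\label{prop:index}
Suppose $\delta_m<\infty$. Let $\phi$ be a polydisc, and let
$\Lambda\subseteq R_m\otimes\Omega$ be a lattice on which $w_\phi\geq0$. Then
\[ \delta_m\,\frac{\ind(\Lambda)}{mN_m}\leq b(\phi). \]
\end{prop}

\begin{proof}
{\it Step 1:} Matrices over a valuation ring have a Smith normal form. So there are
an $\OO$-basis $(s_i)$ of $R_m\otimes\OO$ and elements $a_i\in\Omega^*$ such that
$(a_i^{-1}s_i)$ is a basis of $\Lambda$. The product $f=\prod s_i$ satisfies
\[ w_\phi(f)\geq\sum v(a_i)=\ind(\Lambda). \]
Suppose the proposition fails. Then we can choose $\gamma\in\OO$ with
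$0<v(\gamma)<\infty$ and a positive rational number $c$ such that
\[ v(\gamma)\leq w_\phi(f),\qquad v(\beta)\leq c\,v(\gamma),\qquad
c<\frac{\delta_m}{mN_m}. \]

{\it Step 2:} We pass to a discrete valuation ring. Choose a presentation
$\OO(U)=k[x_1,\dots,x_h]/(P_1,P_2,\dots)$ with finitely many relations, whose first
$n$ generators are the coordinates. Choose $D\geq1$ such that in each $\phi(x_i)$ all
terms of degree greater than $D$ are divisible by $\gamma$. Truncating these series
shows that the following data exist over $\Omega$:
\begin{itemize}
\item a non-zero non-unit $\gamma$ of the valuation ring;
\item a basis $(s_i)$ of $R_m$ over the valuation ring;
\item polynomials $Q_1,\dots,Q_h$ in $\tau$ of degree at most $D$ over the valuation
ring, such that the substitution $x_i\mapsto Q_i$ kills all $P_l$ and $\prod s_i$
modulo $\gamma$, and such that
\[ v\bigl(\det(\partial Q_i/\partial\tau_j)_{i,j\leq n}|_{\tau=0}\bigr)
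\leq c\,v(\gamma). \]
\end{itemize}
Their existence is a first order sentence in the language of valued fields, with
parameters in $k$.

Pick $u\in\Omega^*$ with $v(u)>0$. The theory of algebraically closed non-trivially
valued fields is model complete, \cite{Rob56}. Hence such data exist over the
algebraic closure of $k(u)$ in $\Omega$, and therefore over a finite extension of
$k(u)$. On this extension $v$ is discrete with residue field $k$. Passing to the
completion, we obtain such data over $k((z))$.

{\it Step 3:} Apply Lemma~\ref{lem:jets} to the new data, with $\ell=\ord_z(\gamma)$.
It gives $\lct(f_0)\leq c$, where $f_0$ is the product of the reductions of the
$s_i$. These reductions form a basis of $R_m$, so we have contradicted
\eqref{eq:basis}.
\end{proof}

\subsection{The polydiscs attached to a valuation}\label{ssec:attached}

Let $v$ be a valuation on $X$ with $A(v)<\infty$, and let $U$ be a standard open
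containing its centre. From now on $\Omega$ is an algebraic closure of $K$, equipped
with an extension of $v$. Its residue field is denoted $\kappa$. We regard
$K\otimes_k\Omega$ as an $\Omega$-algebra through the second factor.

The tensor product of the two filtrations defines a function $\vt$ on
$K\otimes_k\Omega$. If $(e_i)$ is an adapted basis of a subspace of $K$, then
\begin{equation}\label{eq:tensor}
\vt\Bigl(\sum e_i\otimes a_i\Bigr)=\min_i\bigl(v(e_i)+v(a_i)\bigr).
\end{equation}
The associated graded ring is $\gr K\otimes_k\gr\Omega$. It is a domain because $k$
is algebraically closed. Hence $\vt$ is a valuation, cf.~\cite{Poi13}.

\begin{prop}\label{prop:disc}
For every positive $\eps\in v(\Omega^*)$ there is a $k$-algebra homomorphism
$\phi_\eps\colon K\to T\otimes_\OO\Omega$ with the following properties. Here
$w_\eps$ denotes the induced semivaluation on $K\otimes_k\Omega$.
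\begin{enumerate}
\item $w_\eps(g\otimes g^{-1}-1)\geq\eps/2$ for all $g\in K^*$.
\item $w_\eps\geq\vt$.
\item $\phi_\eps$ restricts to a polydisc in $U$ with $b(\phi_\eps)\leq A(v)+n\eps$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $\varpi\in\Omega$ with $v(\varpi)=\eps$ and a frame $t$ with
$np\,\theta\leq\eps/2$. Put
\[ \phi_\eps(g)=\sum_JD_J(g)\,\varpi^{|J|}\tau^J. \]
The series $\phi_\eps(g)/g$ has constant term $1$. By Corollary~\ref{cor:taylor}, its
coefficient of $\tau^J$ has value at least $\eps|J|/2$. So it lies in $T$, and (1)
holds. It follows that $w_\eps(g\otimes a)=v(g)+v(a)$, which gives (2).

Since $\OO(U)\subseteq\OO_v$, we also get $\phi_\eps(\OO(U))\subseteq T$. The
coefficient of $\tau_j$ in $\phi_\eps(x_i)$ is
$\varpi\,t_j\,\partial x_i/\partial t_j$. Hence $\beta=\varpi^n\,dx/\dlog t$, which
has value $n\eps+a(v,t)$.
\end{proof}

\section{Quasi-monomiality}\label{sec:qm}

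We keep the notation of Section~\ref{ssec:attached}, fix a choice of $\phi_\eps$ for
every $\eps$, and write $r=r(v)$.

\subsection{An auxiliary section}

The frame used for $\phi_\eps$ changes with $\eps$. The point of the next lemma is
that a single section works for all small $\eps$.

\begin{key}\label{key}
Let $j\geq1$ be an integer with $j^r<N_m$. Then there is $H\in R_m\otimes\Omega$ such
that $\vt(H)=0$ and
\[ w_\eps(H)\geq j\eps/2\qquad\text{for all sufficiently small $\eps$.} \]
\end{key}

\begin{proof}
Put $N=N_m$. Let $e_1,\dots,e_N$ be an adapted basis of $R_m$, and let
$u_i=e_i\otimes e_i^{-1}$. We have $\vt(u_i)=0$. Write $\bar u_i$ for the initial
form of $u_i$ in $\gr K\otimes_k\gr\Omega$.

The kernel of $k[Y_1,\dots,Y_N]\to\gr K$, $Y_i\mapsto\bar e_i$, is a prime ideal of
height at least $N-r$, by Lemma~\ref{lem:trdeg}. It is generated by non-zero
polynomials $Q_l$ which are homogeneous for the weights $v(e_i)$. As $k$ is perfect,
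the Jacobian matrix $\bigl((\partial Q_l/\partial Y_i)(\bar e)\bigr)$ has rank at
least $N-r$ over the fraction field of $\gr K$. Choose $g_l\in K^*$ whose value is
the weight of $Q_l$, and put
\[ Q'_l(Y)=\bar g_l^{\,-1}\,Q_l(\bar e_1Y_1,\dots,\bar e_NY_N)
\in\kappa(v)[Y]\subseteq\kappa[Y]. \]
These polynomials vanish at $(1,\dots,1)$. Their Jacobian matrix at this point is
obtained from the previous one by rescaling rows and columns, so it has rank at least
$N-r$. They also vanish at $\bar u$, because $\kappa$ acts through the second factor
and so
\[ Q'_l(\bar u)=Q_l(\bar e)\otimes\bar g_l^{\,-1}=0. \]

Let $B=\kappa[Y]/(Q'_l)$, and let $\fn\subseteq B$ be the maximal ideal generated by
the $Y_i-1$. Then $\dim_\kappa\fn/\fn^2\leq r$, and therefore
\[ \dim_\kappa B/\fn^j\leq\binom{j-1+r}{r}\leq j^r<N. \]
Hence some non-trivial $\kappa$-linear combination of $Y_1,\dots,Y_N$ lies in
$\fn^j$. Lift its coefficients to $a_i\in\OO$ and put $H=\sum a_iu_i$. One of the
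$a_i$ is a unit, so $\vt(H)=0$ by \eqref{eq:tensor}.

Using the homomorphism $B\to\gr K\otimes_k\gr\Omega$, $Y_i\mapsto\bar u_i$, we can
write
\[ H=P(u_1-1,\dots,u_N-1)+H'. \]
Here $P$ is a polynomial over $\OO$ all of whose monomials have degree at least $j$,
and $\vt(H')>0$. Nothing so far depends on $\eps$. Parts (1) and (2) of
Proposition~\ref{prop:disc} now give
\[ w_\eps(H)\geq\min\{j\eps/2,\ \vt(H')\}. \qedhere \]
\end{proof}

\subsection{Minimisers}

\begin{thm}\label{thm:main}
Every valuation $v$ on $X$ with $A(v)<\infty$ satisfies $A(v)\geq\delta\,S(v)$. If
equality holds, then $v$ is quasi-monomial.
\end{thm}

\begin{proof}
{\it Step 1:} Let $\Lambda_M\subseteq R_M\otimes\Omega$ be the submodule on which
$\vt\geq0$. If $(e_i)$ is an adapted basis of $R_M$, then the $e_i\otimes e_i^{-1}$
form a basis of $\Lambda_M$, by \eqref{eq:tensor}. So $\Lambda_M$ is a lattice of
index $\Sigma_M(v)$, and $w_\eps\geq0$ on it. For large $M$,
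Propositions~\ref{prop:index} and~\ref{prop:disc} give
\[ \delta_M\,S_M(v)\leq A(v)+n\eps. \]
Letting $M\to\infty$ and $\eps\to0$ proves the inequality.

{\it Step 2:} We enlarge the lattice. Fix $m$ and $j\geq1$ with $j^r<N_m$. Let $H$ be
as in Key Lemma~\ref{key}, and fix $\eps$ with $w_\eps(H)\geq j\eps/2$. For $l\geq1$
put $M=2lm$ and
\[ W=H^l\cdot(R_{lm}\otimes\Omega)\subseteq R_M\otimes\Omega. \]
As $K\otimes_k\Omega$ is a domain, $W$ has dimension $N_{lm}$. Both $w_\eps$ and
$\vt$ are additive on products, and $w_\eps\geq\vt$. Hence
\[ w_\eps\geq\vt+lj\eps/2\qquad\text{on $W$.} \]
The quotient $\Lambda_M/(\Lambda_M\cap W)$ is finitely generated and torsion-free
over a valuation ring, hence free. Thus $\Lambda_M\cap W$ is a free direct summand of
$\Lambda_M$ of rank $N_{lm}$. Choose $\gamma\in\Omega$ of value $lj\eps/2$. Then
\[ \Lambda=\Lambda_M+\gamma^{-1}(\Lambda_M\cap W) \]
is a lattice of index $\Sigma_M(v)+N_{lm}\,lj\eps/2$ on which $w_\eps\geq0$. For large
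$l$, Proposition~\ref{prop:index} yields
\[ \delta_M\Bigl(S_M(v)+\frac{j\eps}{4m}\cdot\frac{N_{lm}}{N_{2lm}}\Bigr)
\leq A(v)+n\eps. \]
Letting $l\to\infty$ we obtain
\begin{equation}\label{eq:gain}
\delta\Bigl(S(v)+\frac{j\eps}{2^{n+2}m}\Bigr)\leq A(v)+n\eps.
\end{equation}

{\it Step 3:} Suppose that $A(v)=\delta S(v)$. Then \eqref{eq:gain} says that
$j\leq2^{n+2}nm/\delta$ whenever $j^r<N_m$. Consequently
\[ N_m\leq\bigl(1+2^{n+2}nm/\delta\bigr)^r\qquad\text{for all $m$.} \]
As $N_m/m^n\to\nu>0$, this forces $r=n$. So $v$ is quasi-monomial by
Proposition~\ref{prop:KK}.
\end{proof}

\section{Existence}\label{sec:exists}

We first construct a minimiser over a larger ground field. By
Theorem~\ref{thm:main} it is quasi-monomial, and this allows us to bring it back
to~$k$.

\subsection{Specialisation}

For the corresponding step in characteristic $0$ see \cite{KL}.

\begin{lemma}\label{lem:specialise}
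Let $k'\supseteq k$ be an algebraically closed field and $v'$ a quasi-monomial
valuation on $X_{k'}$. Then there is a quasi-monomial valuation $v$ on $X$ with
\[ A(v)=A(v'),\qquad S(v)\geq S(v'). \]
In particular $\delta(L_{k'})\geq\delta(L)$.
\end{lemma}

\begin{proof}
Let $v'$ be given by a chart $(Y',y,d)$ and weights $\alpha$. Shrinking $Y'$, we may
assume that it maps to $U_{k'}$ for a standard open $U\subseteq X$. Write $dx=h\,dy$.

The chart descends to a finitely generated $k$-subalgebra $B\subseteq k'$. We obtain
an affine scheme $\mathcal{Y}$, an \'etale morphism $y\colon\mathcal{Y}\to\Af^n_B$, a
$B$-morphism $\mathcal{Y}\to U_B$, and $\mathcal{Z}=V(y_1,\dots,y_d)$. After enlarging
and localising $B$, all fibres of $\mathcal{Y}$ and $\mathcal{Z}$ are geometrically
integral, and $\mathcal{Y}\to U_B$ is an open immersion on an open subset meeting
every fibre.

Define the ideals $\fa_\lambda\subseteq\OO(\mathcal{Y})$ as before. Their graded
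pieces are free over $\OO(\mathcal{Z})$, so the quotients
$\OO(\mathcal{Y})/\fa_\lambda$ are flat over $B$. Localising $B$ once more, we can
assume that the initial form of $h$, which has degree $v'(h)$, is non-zero on every
fibre.

Pick a closed point of $\Spec B$. The fibre over it is a chart for $X$. Let $v$ be
the valuation given by this chart and the weights $\alpha$. Then $A(v)=A(v')$ by
Lemma~\ref{lem:monomial}. The spaces $\FF_v^\lambda R_m$ and
$\FF_{v'}^\lambda(R_m\otimes k')$ are the kernels of the base changes of
\[ R_m\otimes_kB\to\OO(\mathcal{Y})/\fa_\lambda \]
along $B\to k$ and $B\to k'$, respectively. Elements of a flat module over a local
ring which are linearly independent modulo the maximal ideal are linearly
independent, \cite[Thm.~7.10]{Mat86}. So the first kernel has at least the dimension
of the second. Hence $S_m(v)\geq S_m(v')$ for all $m$.

Finally, if $v'$ is divisorial then so is $v$, and
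$A(v')=A(v)\geq\delta(L)S(v')$. This gives the last assertion.
\end{proof}

\subsection{Passage to the limit}

The following is a version of the generic limit construction of \cite{Blu18,BJ20}.
We phrase it with ultrapowers, as in \cite{dFM09}.

\begin{thm}\label{thm:exists}
There is a quasi-monomial valuation $v$ on $X$ with $A(v)=\delta\,S(v)$.
\end{thm}

\begin{proof}
Choose divisorial valuations $v_i$ with $A(v_i)=1$ and $S(v_i)\to1/\delta$. Passing
to a subsequence, we may assume that all their centres lie in one standard open $U$.
Let $\UU$ be a non-principal ultrafilter on the set of indices.

The ultrapower $k'=k^\UU$ is algebraically closed, and it is linearly disjoint from
$K$ over $k$ inside $K^\UU$. So the function field $K'$ of $X_{k'}$ is a subfield of
$K^\UU$, and $R_m\otimes k'=R_m^\UU$. An element $g=(g_i)$ of $(K')^*$ is a quotient
of two elements of some $R_m\otimes k'$. By Corollary~\ref{cor:izumi}, the limit
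\[ v'(g)=\lim_\UU v_i(g_i) \]
is therefore finite. This defines a valuation of $K'$, trivial on $k'$, which for the
moment might be trivial. It is non-negative on $\OO(U)\otimes k'$. So its centre lies
in $U_{k'}$, and we may use the trivialisations over $U$ for $v'$ as well as for the
$v_i$.

Choose for each $i$ a basis of $R_m$ adapted to $v_i$. Together they define a basis
of $R_m\otimes k'$. With Proposition~\ref{prop:uniform} this gives
\[ S_m(v')\geq\lim_\UU S_m(v_i)\geq1/\delta-\rho_m. \]
In particular $v'$ is non-trivial.

Let $t=(t^{(i)})$ be a frame of $K'$. The derivations $\partial/\partial x_l$ of $K'$
are computed componentwise in $K^\UU$. So $\dlog t/dx$ is the class of the sequence
$\dlog t^{(i)}/dx$. Thus $t^{(i)}$ is a frame for $\UU$-almost all $i$, and
\[ a(v',t)=\lim_\UU a(v_i,t^{(i)})\leq1. \]
We conclude that $A(v')\leq1$ and $S(v')\geq1/\delta$. By
Lemma~\ref{lem:specialise}, and by Theorem~\ref{thm:main} over $k'$,
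\[ 1\leq\delta\,S(v')\leq\delta(L_{k'})\,S(v')\leq A(v')\leq1. \]
Equality holds throughout, so $v'$ is quasi-monomial, again by
Theorem~\ref{thm:main}. Lemma~\ref{lem:specialise} now provides a quasi-monomial
valuation $v$ on $X$ with $A(v)=1$ and $S(v)\geq1/\delta$. By
Theorem~\ref{thm:main} over $k$, the last inequality is an equality.
\end{proof}

\section{Further questions}\label{sec:future}

\subsection{Singular varieties}

Lemma~\ref{lem:jets} is a form of inversion of adjunction for the product of $U$ with
a curve. Our proof of it needs $U$ to be smooth.

\begin{ques}
Do Theorems~\ref{thm:main} and~\ref{thm:exists} hold for projective klt pairs in
characteristic $p$?
\end{ques}

\subsection{The $\alpha$-invariant}

In Step 2 of the proof of Theorem~\ref{thm:main}, the order of vanishing goes up on a
subspace of relative dimension about $2^{-n}$. This raises the average $S$, but it
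need not raise the maximal order of vanishing.

\begin{ques}
In characteristic $p$, is every valuation computing the $\alpha$-invariant of $L$
quasi-monomial?
\end{ques}

\end{document}
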